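\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem*{mainTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{standingAssumption}{Standing Assumption}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\la}{\lambda}
\newcommand{\sa}{\boldsymbol{\alpha}}
\newcommand{\sbe}{\boldsymbol{\beta}}
\newcommand{\hc}{\hat c}

\begin{document}

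\title{Tangencies and Non-Density of Hyperbolicity in the Connectedness Locus of Complex H\'enon Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every degree $d\geq 3$, hyperbolic maps are not dense among the complex H\'enon maps with connected Julia set. We construct open sets of parameters, with arbitrarily small Jacobian, which meet the connectedness locus exactly in a complex submanifold of codimension two. Every map on this submanifold has a heteroclinic tangency. It follows that the connectedness locus is not the closure of its interior, and that the connectedness locus of cubic maps with a suitable fixed Jacobian has an isolated point. We also obtain nontrivial weakly stable families with a persistent tangency.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{part}{Introduction}

The Fatou conjecture predicts that hyperbolic polynomials are dense in the Mandelbrot set. This article is about the corresponding question for complex H\'enon maps. Their basic theory can be found in \cite{FM}, \cite{FS}, \cite{HO1}, \cite{HO2}, \cite{BS1} and \cite{BS6}, and their parameter loci are discussed in \cite{Xe}.

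We consider the maps
\[ f(x,y)=\bigl(p(x)-ay,\;x\bigr), \]
where $p$ is any polynomial of degree $d$ and $a\neq 0$ is the Jacobian. We write $K^\pm$ for the sets of points with bounded forward and backward orbit, $G^+$ for the forward Green function, and $J=\partial K^+\cap\partial K^-$ for the Julia set. The \emph{connectedness locus} $\MM_d$ is the set of pairs $(p,a)$ for which $J$ is connected.

The best understood members of $\MM_d$ are the perturbations of hyperbolic polynomials with connected Julia set. Hubbard and Oberste-Vorth \cite{HO2} described their Julia sets. Lyubich and Robertson \cite{LR} described their critical loci and proved a rigidity theorem for their foliations. The semi-parabolic maps of Radu and Tanase \cite{RT} are limits of hyperbolic members of $\MM_2$. It is natural to ask whether the whole connectedness locus is reached in this way. Buzzard \cite{Bu1} showed that hyperbolicity is not dense in the full parameter space when $d$ is large. His mechanism is one of persistent bifurcation, whereas Dujardin and Lyubich \cite{DL} proved that a dissipative family contained in $\MM_d$ has no bifurcations. So the Newhouse phenomenon does not settle the question. We show that the answer is nevertheless negative.

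\begin{mainTheorem}
Let $d\geq 3$. There is an open set $\OO$ of parameters, with $|a|$ as small as we wish, such that $\MM_d\cap\OO$ is a nonempty complex submanifold of codimension two. The Jacobian has nonzero differential on this submanifold, and every map in it has a heteroclinic tangency. In particular, hyperbolic maps are not dense in $\MM_d$.
\end{mainTheorem}

We do not treat $d=2$, and we do not decide whether the interior of $\MM_d$ consists of hyperbolic maps.

The mechanism has no counterpart in one variable. Suppose that the unstable manifold of a saddle $\sa$ is tangent to the stable manifold of a saddle $\sbe$. Near the tangency the unstable manifold has infinitely many generations of folds. Their tips accumulate on the tangency at a rate given by the stable multiplier $\rho$ of $\sa$. The transversal slices of $K^+$ are asymptotically self-similar under the unstable multiplier $\la$ of $\sbe$. For $J$ to be connected, every tip has to lie in $K^+$. If $\rho\la^m=1$, the two patterns repeat with a common period, and we can arrange this. We put the tangency at an end of the slice of $K^+$, and we put one tip of each late generation very near another end which points the opposite way. Unfolding the tangency then pushes either the original fold or one of these tips out of $K^+$. Breaking the resonance makes the tips drift out of $K^+$.

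The role of the multipliers at a tangency goes back to the moduli of Palis \cite{Pa}. These were used in $\C^2$ by Buzzard \cite{Bu2} and by Dujardin \cite{Du}, who showed that a persistent homoclinic tangency with a varying modulus forces bifurcations. Tangencies of H\'enon maps near a Chebyshev polynomial were studied, in the real horseshoe setting, by Bedford and Smillie \cite{BSR}. Our recovery estimate after a fold is an elementary case of the binding argument of Benedicks and Carleson \cite{BC}.

\medskip
The paper is organized as follows.

In Section~\ref{sec-cheb} we construct a real polynomial, close to a Chebyshev polynomial, whose filled Julia set has thin ends and whose attracting basin is dense in the invariant interval.

In Section~\ref{sec-phase} we perturb this polynomial so that its homoclinic orbits carry prescribed derivatives. This fixes the geometry of the example.

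In Section~\ref{sec-manifolds} we pass to H\'enon maps with small Jacobian, compute the positions of the folds, and choose the parameters.

In Section~\ref{sec-connected} we prove that the resonant maps with a tangency have connected Julia sets.

In Section~\ref{sec-rigid} we prove that no other nearby map does, and we draw the consequences.

The main symbols are collected in a table at the end.

\part{Polynomials.}

\section{Perturbations of the Chebyshev Polynomial.}\label{sec-cheb}

\subsection{The Poincar\'e Plane.}

Fix $d\geq 3$ and define $p_*$ by $p_*(2\cos\theta)=-2\cos d\theta$. Its filled Julia set is $[-2,2]$. Its critical points are simple, with critical values $\pm2$. We write $P=p\circ p$, and we distinguish the following points of $p_*$:
\begin{itemize}
\item a critical point $c\in(-2,0]$ with $p_*(c)=-2$;
\item the point $\beta=-2$, fixed by $P$ with multiplier $\la=d^4$, and its preimage $\beta'=2$;
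\item the fixed point $\alpha=2\cos\frac{\pi}{d+1}$, with multiplier $\mu=-d$.
\end{itemize}

\begin{standingAssumption}
From now on $p$ is a polynomial of degree $d$ close to $p_*$. The letters $c,\beta,\beta',\la,\alpha,\mu$ denote the holomorphic continuations of these objects.
\end{standingAssumption}

Let $L$ and $M$ be the Poincar\'e functions of $P$ at $\beta$ and $\alpha$. These are the entire functions with
\[ L(\la z)=P(L(z)),\quad M(\mu^2z)=P(M(z)),\quad L(0)=\beta,\quad M(0)=\alpha,\quad L'(0)=M'(0)=1. \]
They depend holomorphically on $p$, they are surjective, and their critical values are postcritical for $p$. The symbols $L^{-1}$ and $M^{-1}$, applied to a point, denote the local inverses at $0$.

Let $\KK$ be the full preimage under $L$ of the filled Julia set of $p$. It is closed, invariant under multiplication by $\la^{\pm1}$, and upper semicontinuous in $p$. For $p_*$ we have $L(z)=-2\cos\sqrt z$ and $\KK=[0,\infty)$. So we may assume that
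\begin{equation}\label{thin}
\KK\cap\{1\leq|z|\leq 2d^4\}\subset\{|\arg z|<1/10\}.
\end{equation}

\begin{lemma}\label{noHalfLine}
If $\la\notin\R$, then $\KK$ contains no half-line.
\end{lemma}
\begin{proof}
Multiplying a half-line in $\KK$ by $\la^{-k}$ and taking a limit, we get a ray from $0$ in $\KK$. Its images under the powers of $\la$ cannot all satisfy \eqref{thin}.
\end{proof}

\begin{lemma}\label{derivatives}
The set $\VV_0=\{p:\ p(c)=\beta\}$ is a smooth hypersurface near $p_*$. Neither $\mathrm{d}\log\la$ nor $4\,\mathrm{d}\log\mu-\mathrm{d}\log\la$ vanishes on its tangent space at $p_*$.
\end{lemma}
\begin{proof}
Adding a multiple of $x^2-4$ to $p_*$ leaves $\beta$ fixed and moves $p(c)$ with nonzero speed. So $\VV_0$ is smooth, and $Q=(x^2-4)(x-c)$ is tangent to it. We differentiate in the direction $Q$. Since $p_*'(2)=-d^2$ and $p_*'(-2)=(-1)^dd^2$, the derivative of $\log\la$ is $8(2+c)/d^2$ for even $d$, and $-16/d^2$ for odd $d$. It is nonzero, and at most $16/9$ in modulus.

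The equation $(4-x^2)p_*''-xp_*'+d^2p_*=0$ gives $(4-\alpha^2)p_*''(\alpha)=-\alpha d(d+1)$. The derivative of $\alpha$ is $Q(\alpha)/(1+d)$. Hence the derivative of $\log\mu$ is
\[ -\Bigl(1+\frac2d\Bigr)\alpha(\alpha-c)+\frac{4-\alpha^2}{d}\leq-2+\frac23, \]
because $\alpha\geq\sqrt2$ and $c\leq 0$. As $16/3>16/9$, the lemma follows.
\end{proof}

\subsection{The Past of the Critical Point.}

The rightmost inverse branch of $p_*$ is $\gamma(2\cos\theta)=2\cos\frac{\pi-\theta}{d}$. Let
\[ X=\{2\cos\theta:\ \epsilon<\operatorname{Re}\theta<\pi-2d\epsilon,\ |\operatorname{Im}\theta|<1\}, \]
with $\epsilon$ so small that $X$ contains $c$ and $p_*^{-2}(\alpha)$. Then $\gamma(X)\Subset X$. Every $p$ near $p_*$ has $d$ inverse branches $\gamma=\gamma_0,\gamma_1,\dots,\gamma_{d-1}$ on a neighborhood of $\overline X$. For $1\leq j\leq d-1$ and $0\leq l\leq d-1$ we put
\[ b_n=\gamma^n(c),\qquad b_{n,j}=\gamma_j(b_{n-1}),\qquad \alpha_j=\gamma_j(\alpha),\qquad \alpha_{j,l}=\gamma_l(\alpha_j). \]
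The points $b_n$ converge geometrically to $\alpha$. The positions of the folds will be given by the numbers
\begin{equation}\label{sigma}
\sigma_{n,j}=\mu\,(b_n-b_{n,j})\prod_{i=1}^{n-1}\frac{\mu}{p'(b_i)},\qquad \sigma_j=\sigma_{\infty,j}=\lim_{n\to\infty}\sigma_{n,j}.
\end{equation}
If $p$ is real, all these points are real and all the $\sigma_{n,j}$ are negative.

\begin{lemma}\label{noCoincidence}
Near $p_*$, every $p\in\VV_0$ outside a countable union of proper analytic subsets has the following property. If $z,z'\in\C^*$, and both $L(z)$ and $L(z')$ are preperiodic, then $z'/z\neq\sigma_i/\sigma_j$ for all $i\neq j$.
\end{lemma}
\begin{proof}
Put $r=\sigma_i/\sigma_j=(\alpha-\alpha_i)/(\alpha-\alpha_j)$. We first check that $r(p_*)$ is irrational. With $\theta=\pi/(d+1)$ and a suitable labelling,
\[ \alpha-\alpha_j=2\cos\theta-2\cos(\theta+2\pi j/d)=4\sin(\pi j/d+\theta)\sin(\pi j/d). \]
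By the Chinese remainder theorem, some Galois automorphism inverts $e^{i\theta}$ and fixes $e^{2\pi i/d}$. It replaces $\theta$ by $-\theta$ in this formula. Put $A=\pi i/d$ and $B=\pi j/d$. If $r(p_*)$ were rational, the number
\[ \sin(A+\theta)\sin(B-\theta)-\sin(A-\theta)\sin(B+\theta)=-\sin(A-B)\sin2\theta \]
would vanish, and it does not.

Next we show that preperiodic points cannot travel far. Let $0<\delta<1$, and choose $k$ such that $p_*^k$ maps every subinterval of $[-2,2]$ of length $\delta/2$ onto $[-2,2]$. Let $(p_t,w_t)$ be a path, with $p_t$ in a small neighborhood of $p_*$, along which a fixed relation $p_t^{n_1}(w_t)=p_t^{n_2}(w_t)$ holds, $n_1>n_2$. The paths $t\mapsto p_t^n(w_t)$, $n\geq0$, are finite in number and stay very near $[-2,2]$. Suppose that one of them reaches diameter $\delta$, and stop at the first moment when this happens. The path with index larger by $k$ then has diameter greater than $3$, a contradiction. So $w_t$ varies by less than $\delta$. The neighborhood of $p_*$ depends only on $\delta$.

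Suppose now that $z'/z=r$. Multiply $z$ and $z'$ by powers of $\la$ so that they lie in a fixed small annulus around $0$, and let $w,w'$ be their images under $L$. Then
\begin{equation}\label{coincidence}
L^{-1}(w')=\la^h\,r\,L^{-1}(w)\qquad\text{for some }h\in\Z.
\end{equation}
Choose a relation $p^{n_1}=p^{n_2}$ satisfied by both points. The triples $(p,w,w')$ satisfying it form a finite branched cover of a small ball in $\VV_0$ around $p_*$. Let $Y$ be an irreducible component through our triple. If $\delta$ was chosen small, then on all of $Y$ the points $w,w'$ stay in the domain of $L^{-1}$ and differ from $\beta$. Over $p_*$ the numbers $L^{-1}(w)$ and $L^{-1}(w')$ are nonzero rational multiples of $\pi^2$, so \eqref{coincidence} fails there. Hence \eqref{coincidence} defines a proper analytic subset of $Y$, which projects to a proper analytic subset of the ball. There are countably many choices of $n_1,n_2,h$ and $Y$.
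\end{proof}

\subsection{A Real Model.}

When all critical points other than $c$ are attracted to one cycle, we let $\BB\subset\KK$ be the preimage under $L$ of the basin of that cycle. The set $\BB$ is invariant under $\la^{\pm 1}$, and the condition $z\in\BB$ is open in $(p,z)$.

\begin{lemma}\label{realModel}
Arbitrarily near $p_*$ there is a real $p_1\in\VV_0$ whose critical points other than $c$ are attracted to one cycle, and which has the following properties.
\begin{enumerate}
\item $\BB\cap(0,\infty)$ is dense in $(0,\infty)$.
\item After relabelling $\gamma_1,\dots,\gamma_{d-1}$, there is $z_0>0$ such that $L(z_0)\in J(p_1)$ and $z_0\sigma_j/\sigma_1\in\BB$ for all $j\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c'\neq c$ be a critical point, and let $z'>0$ be a simple solution of $L(z')=c'$. Let $e_n=L(\la^{-n}z')$, and let $e_n'$ be the preimage of $e_n$ near $\beta'$. These iterated preimages of $c'$ are holomorphic on a fixed neighborhood of $p_*$, and they tend to $\beta$ and $\beta'$. The perturbations $(x^2-4)q(x)$, $\deg q\leq d-2$, fix $\beta$ and $\beta'$ and move the $d-1$ critical values independently. So for large $n$ there is a real $p$ near $p_*$ such that $p(c)=\beta$ and each of the other critical values is $e_n$ or $e_n'$. Then $c'$ is periodic, and its cycle attracts all critical points except $c$. The critical values other than $\beta$ lie in $(\beta,\beta')$. Both facts persist under small real perturbations in $\VV_0$. By Baire's theorem we can choose such a perturbation $p_1$ with the property of Lemma~\ref{noCoincidence}.

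The interval $[\beta,\beta']$ is invariant and contains $L([0,\infty))$. The map $p_1$ is subhyperbolic, so it expands an orbifold metric near its Julia set, and the interior of its filled Julia set is the basin \cite[\S19]{Mi}. Suppose that $J(p_1)$ contains a real interval. By expansion, some iterate of this interval contains a critical point, which must be $c$. The next iterate contains a right neighborhood of $\beta$, and a later one contains $c'$. This is a contradiction, and part 1 follows.

Each component of $[\beta,\beta']\setminus J(p_1)$ is mapped into another, with endpoints going to endpoints. It eventually lands in one of the finitely many components which meet the attracting cycle. So its endpoints are preperiodic. By part 1 there is $s>0$ with $s|\sigma_j|\in\BB$ for all $j$. Increase $s$ until this fails for the first time. The points $s|\sigma_j|$ which have left $\BB$ are mapped by $L$ to preperiodic points of $J(p_1)$. By Lemma~\ref{noCoincidence} there is only one such $j$. We label it $1$ and put $z_0=s|\sigma_1|$.
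\end{proof}

The fine structure of the folds with label $1$ will be given by the numbers
\begin{equation}\label{omega}
\omega_l=\frac{\mu\,(\alpha_{1,l}-\alpha_{1,l_0})}{p'(\alpha_1)(\alpha_1-\alpha)},\qquad 0\leq l\leq d-1.
\end{equation}
We take $\alpha_{1,l_0}$ to be the largest or the smallest of the points $\alpha_{1,l}$, so that for $p_1$ we have $\omega_l<0$ whenever $l\neq l_0$.

\section{Homoclinic Points and Their Phases.}\label{sec-phase}

\subsection{Prescribing a Phase.}

\begin{definition}
A point $t\in\C^*$ is \emph{homoclinic} if $L(\la^nt)=\beta$ and $L'(\la^nt)\neq0$ for large $n$. Such a point moves holomorphically with $p$. The germ $\Psi_t(z)=\la^{-n}L^{-1}\bigl(L(\la^n(t+z))\bigr)$ does not depend on $n$. We define the \emph{phase} $\chi(t)$ and the \emph{nonlinearity} $\nu(t)$ by
\[ \Psi_t^{-1}(z)=\frac{z+\nu z^2+\dotsb}{\chi},\qquad\text{that is,}\qquad \Psi_t(z)=\chi z\bigl(1-\nu\chi z+O(z^2)\bigr). \]
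We write $x\equiv y$ if $x/y$ is an integer power of $\la$.
\end{definition}

Note that $\chi(t)=L'(\la^nt)=\chi(\la t)$. If $w$ is a simple solution of $M(w)=\beta$, we let $M_w^{-1}$ be the local inverse of $M$ at $w$, and we define $\nu_w$ by
\[ M_w^{-1}(L(z))=w+\mathrm{const}\cdot(z+\nu_wz^2+\dotsb). \]

\begin{lemma}\label{steering}
Let $\mathcal S$ be a germ of smooth hypersurface at $p'$, with tangent space close to that of $\VV_0$ at $p_*$. Let $Y$ be a nonvanishing holomorphic function on $\mathcal S$. Suppose that, for $p=p'$, the points $z$ and $w$ are simple solutions of $L(\la^iz)=\alpha$ and $M(w)=\beta$. Then there are $p''\in\mathcal S$ arbitrarily near $p'$, a homoclinic point $t$ of $p''$ arbitrarily near $z$, and $j\in\Z$, such that $\chi(t)-\la^jY$ vanishes at $p''$ and has nonzero differential there along $\mathcal S$. Moreover, $\nu(t)\equiv\nu'$ with $\nu'$ arbitrarily near $\nu_w$.
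\end{lemma}
\begin{proof}
For large $k$ define $t_k$ near $z$ by $L(\la^it_k)=M(\mu^{-2k}w)$. It is holomorphic on a neighborhood of $p'$ which is independent of $k$. Near $t_k$ we have
\[ L(\la^{i+k}t)=M\bigl(\mu^{2k}M^{-1}(L(\la^it))\bigr). \]
Hence $t_k$ is homoclinic, and $\chi(t_k)=(\mu^2/\la)^kC_k$, where $C_k\to M'(w)L'(\la^iz)\neq 0$ uniformly in $p$. Inverting the same formula gives $\nu(t_k)=\la^{i+k}(\nu_w+O(\mu^{-2k}))$.

Write $\log\mu^2=u\log\la+2\pi iu'$ at $p'$, with $u,u'$ real. Then $u$ is close to $1/2$. By Lemma~\ref{derivatives}, the function $H=\log\mu^2-u\log\la-2\pi iu'$ vanishes at $p'$ with nonzero differential along $\mathcal S$. The functions
\[ \frac1k\Bigl(k\log\mu^2-\lfloor ku\rfloor\log\la-2\pi i\lfloor ku'\rfloor+\log(C_k/Y)\Bigr) \]
converge uniformly to $H$. So for large $k$ they have a zero $p''$ near $p'$ with nonzero differential. This is the assertion, with $t=t_k$ and $j=\lfloor ku\rfloor-k$.
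\end{proof}

\subsection{Choice of the Polynomial.}

\begin{proposition}\label{polynomial}
There are a polynomial $p_0$ near $p_*$, a point $v$ with $P^{k_0}(v)=\beta$ and $(P^{k_0})'(v)\neq0$, and homoclinic points $t_1,t_2$, all moving holomorphically with $p$ near $p_0$, with the following properties. Put
\[ \varphi_0=\la^{-k_0}(P^{k_0})'(v),\qquad \varphi_1=\varphi_0\,\chi(t_1),\qquad \chi=\chi(t_2),\qquad \nu=\nu(t_1). \]
Then at $p=p_0$:
\begin{itemize}
\item[\rm(P1)] $p(c)=v$, the other critical points are attracted to one cycle, and $\la\notin\R$;
\item[\rm(P2)] $\varphi_0\sigma_{n,j}\in\BB$ for all $j$ and all $1\leq n\leq\infty$;
\item[\rm(P3)] $\varphi_1\sigma_1=t_2$, and $\varphi_1\sigma_j\in\BB$ for $j\geq2$;
\item[\rm(P4)] $\chi t_2\omega_l\in\BB$ for $l\neq l_0$, and $-\chi t_2^2\nu\in\BB$;
\item[\rm(P5)] $\KK\cap\chi\KK=\{0\}$;
\item[\rm(P6)] $\VV=\{p:\ p(c)=v\}$ is a smooth hypersurface, and both $\la$ and $\varphi_1\sigma_1-t_2$ have nonzero differential along it.
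\end{itemize}
\end{proposition}
\begin{proof}
We start with $p_1$ and $z_0$ from Lemma~\ref{realModel}. Since $\BB\cap(0,\infty)$ is open and dense, there is $\varphi_*<0$ with $\varphi_*\sigma_{n,j}\in\BB$ for all $j$ and $n\leq\infty$. Indeed, we first arrange this for $n=\infty$, which takes care of all large $n$, and then for the finitely many others. In the same way, there is $\kappa<0$ with $-\kappa z_0/4\in\BB$ and $\kappa z_0\omega_l\in\BB$ for $l\neq l_0$. Since $\la>0$ for $p_1$, the inclusion \eqref{thin} gives $\KK\cap\kappa\KK=\{0\}$.

Consider (P2), (P4), (P5) and the condition $t_2\sigma_j/\sigma_1\in\BB$ for $j\geq2$. We have just seen that they hold for the values
\begin{equation}\label{target}
(p,\varphi_0,t_2,\chi,\nu)=\bigl(p_1,\ \varphi_*,\ z_0,\ \kappa,\ 1/(4z_0)\bigr).
\end{equation}
They are open conditions, and they are unchanged if any of the last four entries is multiplied by a power of $\la$. So it is enough to approximate \eqref{target} up to such powers, while achieving (P1), (P6) and $\varphi_1\sigma_1=t_2$. We make several perturbations, each small enough to preserve the open conditions obtained earlier.

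\emph{Step 1.} By Lemma~\ref{derivatives} we can move $p$ in $\VV_0$ so that $\la\notin\R$. The iterated preimages of $\alpha$ under $P$ are dense in $J(p)$, and $\alpha$ is not postcritical. So near $z_0$ there is a simple solution $z$ of an equation $L(\la^iz)=\alpha$. There is also a simple solution of $M(w)=\beta$. To see this, note that $\beta$ or $\beta'$ has a simple preimage near $c'$. This point, or a preimage of it, is not postcritical and is mapped to $\beta$ by an iterate of $P$ with nonzero derivative. Take a preimage of it under $M$, and multiply by the appropriate power of $\mu^2$. Applying Lemma~\ref{steering} twice on $\VV_0$, we get homoclinic points $t_2$ and $t'$ near $z_0$ whose phases are close to $\kappa$ and $\varphi_*$, up to powers of $\la$.

\emph{Step 2.} Put $t_0=\la^{-i'}t'$ with $i'$ large, and $v=L(t_0)$. Locally, $\VV=\{p(c)=v\}$ is a smooth hypersurface $C^1$-close to $\VV_0$. We move $p$ to a nearby point of $\VV$. Then (P1) holds, $\la$ has nonzero differential along $\VV$, and $\varphi_0=\chi(t')/L'(t_0)$ is close to $\varphi_*$ up to a power of $\la$.

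The backward orbit $(b_n)$ provides a simple critical point $w_c$ of $M$ with $M(w_c)=p(c)$, depending holomorphically on $p$ near $p_*$. Since $p(c)=L(t_0)$ and $t_0$ is small and nonzero, there is a simple solution $w$ of $M(w)=\beta$ near $w_c$. We have
\[ M_w^{-1}(L(z))=w_c+\Upsilon\bigl(\sqrt{z-t_0}\bigr), \]
where $\Upsilon$ is univalent on a disk around $0$ which is independent of $i'$. Differentiating twice, we find $\nu_w=1/(4t_0)+O(|t_0|^{-1/2})$. So $\nu_w$ is close to $1/(4z_0)$ up to a power of $\la$.

\emph{Step 3.} Apply Lemma~\ref{steering} on $\VV$, with this $w$ and with $Y=t_2/(\varphi_0\sigma_1)$. We obtain $p_0$ and $t_1$ with $\varphi_1\sigma_1=\la^jt_2$. Replacing $t_2$ by $\la^jt_2$ gives (P3) and (P6).
\end{proof}

\part{H\'enon Maps near Degeneracy.}

\section{Stable and Unstable Manifolds.}\label{sec-manifolds}

We write orbits of $f$ as $(x_n,x_{n-1})$, so that $x_{n+1}=p(x_n)-ax_{n-1}$, and we put $F=f\circ f$. The map $f$ has a saddle fixed point $\sa$ near $(\alpha,\alpha)$, and $F$ has a saddle fixed point $\sbe$ near $(\beta,p(\beta))$. From now on $\la$ is the unstable multiplier of $F$ at $\sbe$, while $\mu$ and $\rho=a/\mu$ are the multipliers of $f$ at $\sa$.

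\begin{convention}
The functions constructed below are holomorphic in $(p,a)$ on a fixed neighborhood of $(p_0,0)$, including $a=0$. The constants in $O(\cdot)$ are uniform on this neighborhood and independent of the integers $T,n,k$. The sets $\KK,\BB$ and the numbers $\chi,\nu,\sigma_{n,j},\omega_l,\varphi_0,\varphi_1$ are those of $p_0$, unless their dependence on $p$ is indicated. We let $D$ be a small disk centered at the critical point $c$ of $p_0$.
\end{convention}

Points with $|x|\geq\max(3,|y|)$ escape forward, with $|x|$ increasing. If $a\neq0$, points with $|y|\geq\max(3,|x|)$ escape backward. Hence an orbit in $K^-$ with $|x_0|<3$ has $|x_n|<3$ for all $n\leq0$.

\subsection{The Saddle $\sbe$.}

\begin{lemma}\label{linearization}
There are a function $\xi$ on a box $B=\{|x-\beta|<r_B,\ |y|<4\}$ and an entire parametrization $\psi$ of $W^u(\sbe)$, with $F(\psi(z))=\psi(\la z)$, which have the following properties. The local stable manifold is $\{\xi=0\}$, and $\xi(\psi(z))=z$ for small $z$. For $a=0$ we have $\xi=L^{-1}(x)$, and the first coordinate of $\psi$ is $L$. As long as the $F$-orbit of $q$ stays in $B$,
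\begin{equation}\label{xi}
\xi(F^kq)=\la^k\xi(q)\bigl(1+O(a\,\xi(q))\bigr).
\end{equation}
If $q\in B$, $k$ is large and $\la^k\xi(q)$ lies in a given bounded set, then
\begin{equation}\label{inclination}
F^kq=\psi\Bigl(\la^k\xi(q)\bigl(1+O(a\,\xi(q))\bigr)\Bigr)+O(|a|^{k/2}).
\end{equation}
\end{lemma}
\begin{proof}
The local stable manifold is a graph over $|y|<4$, and the local unstable manifold is a graph over a disk around $\beta$. Both depend holomorphically on $(p,a)$, also at $a=0$ (compare \cite{HO2} and \cite[\S3]{LR}). Let $\zeta$ and $\eta$ be the horizontal and vertical displacements from these graphs. In these coordinates
\[ F(\zeta,\eta)=\bigl(\zeta A(\zeta,\eta),\ O(a\eta)\bigr), \]
and $A$ does not depend on $\eta$ when $a=0$. Composing $\zeta$ with the Koenigs function of $F$ on the unstable manifold, we may assume that $A(\zeta,0)=\la$. Put $\xi=\zeta\prod_{i\geq0}A(0,\eta_i)/\la$, where $(0,\eta_i)=F^i(0,\eta)$. The quotient $(\xi\circ F)/(\la\xi)$ equals $1$ when $\xi=0$, when $\eta=0$, and when $a=0$. So it is $1+O(a\xi\eta)$.

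Along an orbit in $B$ the coordinate $\eta$ is multiplied by $O(a)$ at each step, so $|\xi\eta|$ decreases geometrically. This gives \eqref{xi}. It gives \eqref{inclination} while the orbit stays in $B$, and a bounded number of further iterates gives the general case.
\end{proof}

Choose $k_1,k_2$ with $L(\la^{k_1}t_1)=L(\la^{k_2}t_2)=\beta$. We continue $t_2$ to $a\neq0$ by the equation $\xi(F^{k_2}\psi(t_2))=0$, and we put $\KK_f=\psi^{-1}(K^+)$.

\begin{lemma}\label{tubes}
Let $(p,a)\to(p_0,0)$ along a sequence, and let $z\in\C^*$ be fixed. Let $q$ be a point, varying along the sequence, which satisfies one of the following conditions for some varying integer $k$:
\begin{enumerate}
\item $q\in B$ and $\xi(q)=\la^k(z+o(1))$;
\item $q=\psi(t_2+w)+o(w)$, where $w\to0$ and $\chi w=\la^k(z+o(1))$.
\end{enumerate}
If $z\in\BB$, then eventually $q\in K^+$. If $z\notin\KK$, then eventually $q\notin K^+$.
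\end{lemma}
\begin{proof}
In case 1, \eqref{xi} allows us to iterate until $k$ is bounded. Along a subsequence, $q$ then converges to a point $(L(\la^kz),y)$. Under the map with parameters $(p_0,0)$, this point is attracted to the sink if $z\in\BB$, and it escapes if $z\notin\KK$. Both properties are open in the point and the parameters. In case 2 we have $\xi(F^{k_2}q)=\la^{k_2}\chi w(1+o(1))$, so case 1 applies to $F^{k_2}q$.
\end{proof}

The next lemma expresses that the ends of $\KK_f$ at $0$ and at $t_2$ point in different directions.

\begin{lemma}\label{separation}
There are $r,\epsilon>0$ such that the following holds for all $(p,a)$ near $(p_0,0)$. If $z\in\KK_f$, $t_2+z'\in\KK_f$ and $|z'|\leq r$, then $|z-z'|\geq\epsilon|z|$.
\end{lemma}
\begin{proof}
Otherwise there are sequences with $(p,a)\to(p_0,0)$, $z'\to0$ and $z'/z\to1$. Along a subsequence, $z=\la^k(z_\infty+o(1))$ with $z_\infty\neq0$. The two cases of Lemma~\ref{tubes} give $z_\infty\in\KK$ and $\chi z_\infty\in\KK$. This contradicts (P5).
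\end{proof}

\subsection{The Future of a Fold.}

For a large integer $T$, define $v_T$ near $v$ by $P^{k_0}(v_T)=L(\la^{k_0-T}t_1)$. Let $z_j=p_0^{j-1}(v_T)$, $j\geq 1$. This orbit follows that of $v$ to the cycle of $\beta$, stays there for about $2T$ steps, makes the homoclinic excursion given by $t_1$, and lands on $\beta$.

Let $\Omega$ be the union of the orbit of $v$ and the two-sided homoclinic orbit given by $t_1$. It is compact and forward invariant, and it contains no critical point. The orbit $(z_j)$ lies as near $\Omega$ as we wish when $T$ is large. It spends all but a bounded number of steps near the cycle of $\beta$, so it is expanding with constants independent of $T$.

It follows that the operator $(u_j)\mapsto(u_{j+1}-p_0'(z_j)u_j)$ on bounded sequences has a uniformly bounded inverse. The implicit function theorem now gives local stable manifolds $x=h_j(y)$, $|y|<4$, uniformly close to the lines $x=z_j$, with
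\begin{equation}\label{stable}
p(h_j(y))-ay=h_{j+1}(h_j(y)),\qquad h_j'=O(a).
\end{equation}
For $a=0$ we have $h_1=v_T(p)$. The graph of $h_1$ is mapped by $F^{T+k_1}$ into $\{\xi=0\}$.

For $x_0\in D$ we write $q(\zeta,x_0)=(h_1(x_0)+\zeta,\ x_0)$. In the next subsection we will specify a point $\hc\in D$, holomorphic in $(p,a)$ and equal to $c$ when $a=0$.

\begin{lemma}\label{future}
Let $T\to\infty$ and $(p,a)\to(p_0,0)$.
\begin{enumerate}
\item As $\zeta\to0$, we have $\xi(F^{k_0}q(\zeta,x_0))=\la^{k_0}\varphi_0\zeta(1+o(1))+O(\la^{-T})$.
\item There is a function $\varphi$ of $(p,a)$, bounded uniformly in $T$ and converging to $\varphi_1(p)$ when $a=0$, with the following property. If $z$ is bounded and $k\to\infty$, then
\[ F^{T+k}q(\la^{-T-k}z,x_0)=\psi(w)+O(|a|^{k/3}), \]
where
\[ w=\varphi z\Bigl(1-(\nu+o(1))\,\varphi z\,\la^{-k}+O(x_0-\hc)\Bigr). \]
\end{enumerate}
If $T$ and $(p,a)$ do not tend to these limits, the formula in part 2 still holds with $O(1)$ in place of $o(1)$.
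\end{lemma}
\begin{proof}
The orbit of $q(0,x_0)$ stays close to $(z_j)$. So its $F$-orbit is in $B$ from time $k_0$ until a bounded time before $T$. By \eqref{xi}, the value of $\xi$ at time $k_0$ is $\la^{k_0-T}$ times a number close to $t_1$. Part 1 follows by differentiating $\xi\circ F^{k_0}$ in $\zeta$.

The same argument and \eqref{inclination} show that $F^Tq(\la^{-T}z,x_0)$ is close to $\psi(t_1)$ when $z$ lies in a fixed small disk. Hence
\[ \Theta(z,x_0)=\la^{-k_1}\,\xi\bigl(F^{T+k_1}q(\la^{-T}z,x_0)\bigr) \]
is holomorphic in $(z,x_0,p,a)$ and bounded, uniformly in $T$. It vanishes for $z=0$. For $a=0$ it converges to $\Psi_{t_1}(\varphi_0(p)z)$ as $T\to\infty$. Put $\varphi=\partial_z\Theta(0,\hc)$. By the Cauchy estimates,
\[ \Theta(z,x_0)=\varphi z\bigl(1-(\nu+o(1))\varphi z+O(z^2)+O(x_0-\hc)\bigr). \]
Substitute $\la^{-k}z$ for $z$, and apply \eqref{inclination} for the remaining $k-k_1$ steps.
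\end{proof}

\subsection{The Past of a Fold.}

The graph transform gives a function $g\colon X\to X$, close to $\gamma$, which is an inverse branch of $p-ag$. Its graph $y=g(x)$ is a piece of $W^u(\sa)$. The derivative of $g$ at its fixed point is $1/\mu$.

Consider an orbit in $K^-$ with $x_0\in D$. As long as $x_{-i}\in X$, the point $x_{-i-1}$ lies within $O(a)$ of one of the points $\gamma_j(x_{-i})$. We say that the orbit has \emph{type} $(n,j)$ if, going backward, the first $n-1$ branches are $\gamma$ and the next is $\gamma_j$ with $j\geq1$. If all the branches are $\gamma$, the orbit has \emph{type} $\infty$.

\begin{lemma}\label{past}
An orbit of type $\infty$ has $x_{-1}=g(x_0)$. For an orbit of type $(n,j)$, put $u=ax_{-n-1}$. Then
\[ -a\bigl(x_{-1}-g(x_0)\bigr)=\rho^nS_{n,j}(x_0,u),\qquad x_{-n}=R_{n,j}(x_0,u). \]
Here $S_{n,j}$ and $R_{n,j}$ are holomorphic for $x_0\in D$ and $u$ in a fixed disk around $0$. They are uniformly bounded, and they converge uniformly as $n\to\infty$. Let $S_j=\lim S_{n,j}$. For $a=0$,
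\[ S_{n,j}(c,0)=\sigma_{n,j}(p),\qquad \partial_u\log S_j(c,0)=\frac{1}{p'(\alpha_j)(\alpha_j-\alpha)}. \]
\end{lemma}
\begin{proof}
Regard $x_0$ and $u$ as independent variables. The equations
\[ x_{-i}=\gamma(x_{-i+1}+ax_{-i-1})\quad(1\leq i<n),\qquad x_{-n}=\gamma_j(x_{-n+1}+u) \]
ask for a fixed point of a map which sends $X^{n-1}$ into a relatively compact subset. This map uniformly contracts the maximum of the hyperbolic distances. So there is a unique solution, and it is holomorphic in all the variables. Each coordinate of the map depends only on the neighboring ones, so the influence of either end of the segment decays geometrically. In particular, for each fixed $i$ both $x_{-i}$ and $x_{-n+i}$ converge uniformly as $n\to\infty$. Also, for some $\vartheta<1$, the point $x_{-i}$ lies within $O(\vartheta^i+\vartheta^{n-i})$ of the fixed point of $g$.

Put $\eta_i=x_{-i-1}-g(x_{-i})$. For $i\leq n-2$ we have $(p-ag)(x_{-i-1})=x_{-i}+a\eta_{i+1}$, and hence
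\[ \eta_i=g(x_{-i}+a\eta_{i+1})-g(x_{-i})=\rho\,\eta_{i+1}E_i,\qquad E_i=\mu\int_0^1g'(x_{-i}+ta\eta_{i+1})\,dt. \]
Thus $\eta_i=O(a\eta_{i+1})$, which also proves the assertion about type $\infty$. We obtain
\[ S_{n,j}=-\mu\,\eta_{n-1}\prod_{i=0}^{n-2}E_i,\qquad E_i=1+O(\vartheta^i+\vartheta^{n-i}). \]
These products are uniformly bounded and converge uniformly. For $a=0$ and $x_0=c$ we have $E_i=\mu/p'(b_{i+1})$ and $\eta_{n-1}=\gamma_j(b_{n-1}+u)-b_n$. The last two formulas of the lemma follow.
\end{proof}

Let
\[ \Phi(x)=p(x)-ag(x)-h_1(x). \]
It has a unique critical point $\hc$ in $D$, which is nondegenerate, and we put $\tau=\Phi(\hc)$. The equation $\tau=0$ says that the image of the graph of $g$ has a quadratic tangency with the graph of $h_1$. This is a tangency between $W^u(\sa)$ and $W^s(\sbe)$.

For an orbit of type $(n,j)$, the point $(x_1,x_0)$ is $q(\zeta_1,x_0)$, where
\begin{equation}\label{fold}
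\zeta_1=\Phi(x_0)+\rho^nS_{n,j}(x_0,ax_{-n-1}).
\end{equation}
For type $\infty$ the second term is absent. Finally, we put $\sigma=S_1(\hc,a\alpha_{1,l_0}(p))$. By Lemma~\ref{past} and \eqref{omega}, as $(p,a)\to(p_0,0)$,
\begin{equation}\label{fine}
S_1(\hc,ay)=\sigma\bigl(1+\rho\,(\omega_l+o(1))\bigr)\qquad\text{if }y=\alpha_{1,l}+o(1).
\end{equation}

\subsection{Choice of the Parameters.}

Take $s_0\in\BB$. By Lemma~\ref{noHalfLine} and compactness of the circle of directions, there are a compact set $E_0\subset\C\setminus\KK$ and a constant $C_0$ such that every half-line from $s_0$ meets $E_0$ within distance $C_0|s_0|$. Multiply $s_0$ and $E_0$ by a large negative power of $\la(p_0)$, and call the results $s$ and $E$. By (P4) we may assume that
\begin{equation}\label{offset}
s+\chi t_2\omega_l\in\BB\ \text{ for all }l,\qquad (2C_0+2)|s|<\tfrac12\epsilon r|\chi|,
\end{equation}
where $r$ and $\epsilon$ come from Lemma~\ref{separation}.

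Let $m$ be a large integer. Choose $N=N(m)\geq m$ so that $|S_{n,j}-S_j|\leq(2d^4)^{-2m}$ for all $n>N$, and put
\[ T=mN+\lfloor m/2\rfloor,\qquad \delta=\log(\rho\la^m). \]
The logarithm is the principal one, and it will be used only near $\delta=0$. Thus the tangency makes its excursion at a scale halfway between the folds of generations $N$ and $N+1$.

\begin{lemma}\label{parameters}
For large $m$ there is a H\'enon map $f_m$, with parameters tending to $(p_0,0)$ as $m\to\infty$, which satisfies
\[ \tau=0,\qquad\delta=0,\qquad\varphi\sigma=t_2+\la^{-m}s/\chi. \]
Near $f_m$ the set $\Sigma=\{\tau=\delta=0\}$ is a submanifold of codimension two, and $a$ has nonzero differential on it.
\end{lemma}
\begin{proof}
The equation $\delta=0$ reads $a=\mu\la^{-m}$. By Rouch\'e's theorem it defines a nonvanishing holomorphic function $a=a_m(p)$, which tends to $0$ uniformly on a neighborhood of $p_0$. After this substitution, $\tau$ and $\varphi\sigma-t_2-\la^{-m}s/\chi$ converge uniformly to $p(c)-v(p)$ and $\varphi_1(p)\sigma_1(p)-t_2(p)$. By (P6) these limits vanish at $p_0$ and have independent differentials. This gives $f_m$ and the smoothness of $\Sigma$.

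The tangent space of $\Sigma$ at $f_m$ converges to that of $\VV\times\{0\}$. On $\Sigma$ we have $\log a=\log\mu-m\log\la$, whose differential is nonzero for large $m$ by (P6).
\end{proof}

We fix neighborhoods $\OO_m$ of $f_m$, shrinking to $(p_0,0)$, so small that on them
\begin{equation}\label{tuning}
\varphi\sigma=t_2+\la^{-m}(s+o(1))/\chi.
\end{equation}
Here and below, $o(1)$ refers to $m\to\infty$.

\part{The Connectedness Locus.}

\section{Maps with Connected Julia Set.}\label{sec-connected}

We recall the criterion of Bedford and Smillie \cite{BS6} (see also the account in \cite{Be}).

\begin{theorem}\label{criterion}
Let $0<|a|<1$, and let $q$ be a saddle point of $f$. Then $J$ is connected if and only if the restriction of $G^+$ to $W^u(q)\setminus K^+$ has no critical points.
\end{theorem}

\begin{standingAssumption}
In this section $m$ is large and $f\in\Sigma\cap\OO_m$. Thus $\tau=0$ and $\rho=\la^{-m}$.
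\end{standingAssumption}

\subsection{Trapping the Tips of the Folds.}

\begin{lemma}\label{trapping}
Every orbit of type $(n,j)$ with $|x_0-\hc|\leq|\rho|^{3n/4}$ lies in $K^+$.
\end{lemma}
\begin{proof}
It is enough to consider an arbitrary sequence of such orbits with $m\to\infty$, and to prove the assertion along a subsequence. Since $\tau=0$, we have $\Phi(x_0)=O(|\rho|^{3n/2})$.

\emph{Case 1: $n\leq N$.} By \eqref{fold}, $\zeta_1=\la^{-mn}(\sigma_{n,j}+o(1))$. Also $\la^{-T}=o(\la^{-mn})$. By part 1 of Lemma~\ref{future},
\[ \xi\bigl(F^{k_0}(x_1,x_0)\bigr)=\la^{k_0-mn}\bigl(\varphi_0\sigma_{n,j}+o(1)\bigr). \]
The numbers $\varphi_0\sigma_{n,j}$, $n\leq\infty$, form a compact subset of $\BB$ by (P2). So Lemma~\ref{tubes} applies.

In the remaining cases $n>N$. We put $k=mn-T\geq m/2$ and write $\zeta_1=\la^{-T-k}z$. By \eqref{fold} and the choice of $N$,
\[ z=S_j(\hc,ax_{-n-1})+o(\rho),\qquad x_0-\hc=o(\rho). \]
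By part 2 of Lemma~\ref{future}, the orbit passes within $o(\rho)$ of $\psi(w)$, where
\begin{equation}\label{position}
w=\varphi z-(\nu+o(1))(\varphi z)^2\la^{-k}+o(\rho).
\end{equation}

\emph{Case 2: $n>N$ and $j\geq2$.} Then $w\to\varphi_1\sigma_j$, which lies in $\BB$ by (P3). So the orbit is attracted to the sink.

If $j=1$, we may assume that $x_{-n-1}=\alpha_{1,l}+o(1)$ for a fixed $l$. By \eqref{fine} and \eqref{tuning},
\[ \varphi z=t_2+\la^{-m}\bigl(s+\chi t_2\omega_l+o(1)\bigr)/\chi. \]

\emph{Case 3: $n=N+1$ and $j=1$.} Then $k=\lceil m/2\rceil$, so the quadratic term of \eqref{position} dominates the terms of size $\la^{-m}$:
\[ \chi(w-t_2)=\la^{-k}\bigl(-\chi t_2^2\nu+o(1)\bigr). \]
We conclude by (P4) and case 2 of Lemma~\ref{tubes}.

\emph{Case 4: $n\geq N+2$ and $j=1$.} Then $k\geq3m/2$, so the quadratic term is $o(\rho)$:
\[ \chi(w-t_2)=\la^{-m}\bigl(s+\chi t_2\omega_l+o(1)\bigr). \]
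We conclude by \eqref{offset} and case 2 of Lemma~\ref{tubes}.
\end{proof}

\subsection{Transversality along Escaping Orbits.}

A tangent vector along an orbit is a sequence with $u_{n+1}=p'(x_n)u_n-au_{n-1}$. Suppose that $x_0\in D$. While the orbit follows $(z_j)$, we put $\zeta_j=x_j-h_j(x_{j-1})$, and we let $\ell_j$ be the derivative of $\log\zeta_j$ along the tangent vector.

\begin{lemma}\label{recovery}
There is a constant $C_1$ such that, for every sufficiently small $r_1>0$, the following holds for large $m$. Suppose that $0<|\zeta_1|\leq r_1$ and $0<|u_0|\leq r_1|\ell_1|$. Then there is a first $k$ with $|\zeta_k|>r_1$. The points $x_1,\dots,x_k$ lie within $C_1r_1$ of $\Omega$, and
\[ u_k\neq0,\qquad|u_{k-1}|\leq C_1|u_k|. \]
\end{lemma}
\begin{proof}
By \eqref{stable}, $\zeta_{j+1}=\zeta_jA_j$, where $A_j$ is the divided difference of $p-h_{j+1}$ between $x_j$ and $h_j(x_{j-1})$. While $|\zeta_j|\leq r_1$, the number $A_j$ is close to $p_0'(z_j)$. So $|\zeta_j|$ grows at a uniform geometric rate. This gives the existence of $k$, the assertion about $\Omega$, and the bound $\sum_{j\leq k}|\zeta_j|\leq Cr_1$. As a function of $(x_j,x_{j-1})$, $\log A_j$ has bounded derivatives. Hence
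\[ |\ell_{j+1}-\ell_j|\leq C\bigl(|u_j|+|u_{j-1}|\bigr),\qquad u_j=\zeta_j\ell_j+O(a)\,u_{j-1}. \]
Suppose that $j<k$ and $|\ell_i-\ell_1|\leq|\ell_1|/2$ for $i\leq j$. The second relation gives $\sum_{i=0}^j|u_i|\leq C'r_1|\ell_1|$. The first then gives $|\ell_{j+1}-\ell_1|\leq2CC'r_1|\ell_1|\leq|\ell_1|/2$, if $r_1$ is small. By induction,
\[ |u_{k-1}|\leq C'r_1|\ell_1|,\qquad |u_k|\geq\tfrac12r_1|\ell_1|-O(a)|u_{k-1}|\geq\tfrac13r_1|\ell_1|. \qedhere \]
\end{proof}

\begin{theorem}\label{connected}
For large $m$, every $f\in\Sigma\cap\OO_m$ has connected Julia set.
\end{theorem}
\begin{proof}
The compact set consisting of $c$, the points $b_{n,j}$ and the points $\alpha_j$ is disjoint from $\Omega$. Indeed, its points eventually land on $c$ or $\alpha$ under $p_0$, and those of $\Omega$ do not. We choose the constants in the following order.

First, $r_1$ is so small that this compact set stays at a definite distance from the $C_1r_1$-neighborhood of $\Omega$. Second, we shrink $D$ to a radius $r_0$ which is small in terms of $r_1$. Third, we choose closed disks around the other critical points, contained in the basin of $p_0$, and a lower bound $b>0$ for $|p'|$ outside these disks and $D$. Fourth, we take $A$ larger than $C_1$, $2/b$ and $|g'|$ near $\alpha$. Finally, $m$ is large.

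Let $(x_n)$ be an orbit in $W^u(\sa)\setminus K^+$, and let $(u_n)$ be a nonzero vector tangent to $W^u(\sa)$ along it. The orbit avoids the disks around the other critical points. Call a time $n$ \emph{regular} if $u_n\neq0$ and $|u_{n-1}|\leq A|u_n|$. All sufficiently negative times are regular. We prove by induction that each regular time is followed by another one, and that at the times in between $x_n$ lies within $C_1r_1$ of $\Omega$. Call the current regular time $0$.

If $x_0\notin D$, then $|u_1|\geq(b-|a|A)|u_0|\geq\frac b2|u_0|$. So the time $1$ is regular.

Suppose that $x_0\in D$ and that the orbit has type $(n,j)$. Since it escapes, Lemma~\ref{trapping} gives $|x_0-\hc|>|\rho|^{3n/4}$. The point $x_{-n}$ is close to $b_{n,j}$, so the time $-n$ is regular by the inductive hypothesis. Differentiating $x_{-n}=R_{n,j}(x_0,ax_{-n-1})$, we get
\[ |u_{-n-1}|\leq A|u_{-n}|\leq AC\bigl(|u_0|+|a||u_{-n-1}|\bigr), \]
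and so $|a\,u_{-n-1}|\leq|u_0|$. By \eqref{fold}, the derivative of $\zeta_1$ along the vector is $(\Phi'(x_0)+O(\rho^n))u_0$. Now $|\Phi'(x_0)|$ is comparable to $|x_0-\hc|$, while $\rho^n=o(|x_0-\hc|)$. Also $|\zeta_1|\leq C|x_0-\hc|^{4/3}$, and $\zeta_1\neq0$ because the orbit escapes. Therefore
\begin{equation}\label{angle}
|\ell_1|\geq C^{-1}|x_0-\hc|^{-1/3}|u_0|.
\end{equation}

If the orbit has type $\infty$, then the point lies on the graph of $g$ and the vector is tangent to this graph. In this case $\zeta_1=\Phi(x_0)\neq0$ and $\ell_1=u_0\Phi'(x_0)/\Phi(x_0)$, so \eqref{angle} holds again.

The constant in \eqref{angle} does not depend on $r_0$. For small $r_0$ the hypotheses of Lemma~\ref{recovery} are therefore satisfied, and that lemma provides the next regular time. This completes the induction.

Since $x_n\to\infty$, all large times are regular. For them
\[ \frac{u_{n+1}}{x_{n+1}}=d\,\bigl(1+O(1/x_n)\bigr)\,\frac{u_n}{x_n}. \]
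So $d^{-n}u_n/x_n$ has a nonzero limit. This limit is the value of $2\,\partial G^+$ on the vector, since $G^+=\lim d^{-n}\log|x_n|$. Thus $G^+$ has no critical point on $W^u(\sa)\setminus K^+$, and Theorem~\ref{criterion} applies.
\end{proof}

\section{Rigidity of the Tangency.}\label{sec-rigid}

\subsection{Two Folds Which Cannot Be Moved.}

We now fix a large $m$, put $f=f_m$, and consider arbitrary maps near $f$. We will use two families of graphs over $D$ in $W^u(\sa)$. The first consists of the graph of $g$.

The second consists of graphs $\Gamma_n$, for large $n$. The points of $\Gamma_n$ have type $(n,1)$, with $y=x_{-n-1}$ near $\alpha_{1,l_0}$ and $x_{-n-2}=g(y)$. For each $x_0\in D$ there is exactly one such point, obtained by solving
\[ p(y)-ag(y)=R_{n,1}(x_0,ay). \]
By Lemma~\ref{past}, the solution $y$ is holomorphic in $x_0$ and in the parameters, and it converges uniformly as $n\to\infty$. Let $y_*$ be its limit for the map $f$ at $x_0=\hc$, and put $z_*=\varphi\,S_1(\hc,ay_*)$. Since $\omega_{l_0}=0$, the formulas \eqref{fine} and \eqref{tuning} give
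\begin{equation}\label{zstar}
z_*=t_2+\la^{-m}(s+o(1))/\chi.
\end{equation}

\begin{lemma}\label{limit}
Let $f^{(i)}\to f$ be maps with connected Julia sets, and let $n_i\to\infty$. Suppose that $\varphi\la^{mn_i}\tau\to z$ and $n_i\delta\to\theta$, where the left sides are evaluated at $f^{(i)}$. Then
\[ z\in\KK_f\qquad\text{and}\qquad z+e^\theta z_*\in\KK_f. \]
\end{lemma}
\begin{proof}
Put $n=n_i$. Parametrize the graph of $g$ and the graph $\Gamma_n$ of the map $f^{(i)}$ by $x_0=\hc+\la^{-mn/2}t$, with $t$ in the unit disk. We have $(\rho\la^m)^n=e^{n\delta}$. By \eqref{fold}, the functions $\varphi\la^{mn}\zeta_1$ converge uniformly to $w_0+Ct^2$, where $C\neq0$. Here $w_0=z$ on the first graph and $w_0=z+e^\theta z_*$ on the second. By part 2 of Lemma~\ref{future}, the images of these parametrized disks under the $(2mn+1)$-th iterate of $f^{(i)}$ converge uniformly to $t\mapsto\psi(w_0+Ct^2)$.

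Suppose that $w_0\notin\KK_f$. The function $G^+\circ\psi$ is positive and harmonic on $\C\setminus\KK_f$, and it vanishes on $\KK_f$. So it is not constant near $w_0$, and $G^+(\psi(w_0+Ct^2))$ has an isolated critical point at $t=0$. The Green function depends continuously on the parameters. By Hurwitz's theorem, for large $i$ the Green function of $f^{(i)}$ has a critical point on its unstable manifold $W^u(\sa)$ outside $K^+$. This contradicts Theorem~\ref{criterion}.
\end{proof}

Put $\theta_0=2C_0|s|\,|\la|^{-m}/|\chi t_2|$.

\begin{lemma}\label{obstruction}
For large $m$ the following statements hold.
\begin{enumerate}
\item If $|\theta|\leq\theta_0$ and $\frac r2|\la|^{-m}\leq|z|\leq\frac r2$, then $z$ and $z+e^\theta z_*$ do not both lie in $\KK_f$.
\item For every $\omega$ with $|\omega|=1$ there is $t\in(0,\theta_0)$ such that $e^{t\omega}z_*\notin\KK_f$.
\end{enumerate}
\end{lemma}
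\begin{proof}
For $|\theta|\leq\theta_0$, the formula \eqref{zstar} gives
\begin{equation}\label{slide}
\chi\,(e^\theta z_*-t_2)=\la^{-m}\bigl(s+\la^m\chi t_2\theta+o(1)\bigr).
\end{equation}
In part 1, write $z+e^\theta z_*=t_2+z'$. By \eqref{slide} and \eqref{offset},
\[ |z'-z|\leq(2C_0+2)|s|\,|\la|^{-m}/|\chi|<\tfrac12\epsilon r|\la|^{-m}\leq\epsilon|z|. \]
In particular $|z'|\leq r$. So the assertion follows from Lemma~\ref{separation}.

In part 2, the point $s+\la^m\chi t_2\,t\omega$ runs along a half-line from $s$ as $t$ increases. It meets the compact set $E\subset\C\setminus\KK$ for some $t\in(0,\theta_0/2]$. By \eqref{slide} and case 2 of Lemma~\ref{tubes}, we have $e^{t\omega}z_*\notin\KK_f$ for this $t$. The required size of $m$ is independent of $\omega$, because $E$ is compact.
\end{proof}

\begin{theorem}\label{rigid}
For large $m$, every map sufficiently near $f_m$ which has connected Julia set lies in $\Sigma$.
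\end{theorem}
\begin{proof}
Suppose that $f^{(i)}\to f$ have connected Julia sets and do not lie in $\Sigma$. Write $\tau_i,\delta_i$ for their values of $\tau,\delta$. Both tend to $0$. If $\tau_i\neq0$, let $n_i$ be the largest integer with $|\varphi\la^{mn_i}\tau_i|\leq r/2$. If $\tau_i=0$, put $n_i=\infty$; in this case $\delta_i\neq0$. Then $n_i\to\infty$. After passing to a subsequence there are two cases.

\paragraph{Case 1. $n_i|\delta_i|\leq\theta_0$.}
Then $n_i$ is finite. We may assume that $n_i\delta_i\to\theta$ and $\varphi\la^{mn_i}\tau_i\to z$. These limits satisfy the hypotheses of part 1 of Lemma~\ref{obstruction}, and this contradicts Lemma~\ref{limit}.

\paragraph{Case 2. $n_i|\delta_i|>\theta_0$.}
We may assume that $\delta_i/|\delta_i|\to\omega$. Take $t$ from part 2 of Lemma~\ref{obstruction}, and put $n_i'=\lfloor t/|\delta_i|\rfloor$. Then $n_i'\to\infty$ and $n_i'\delta_i\to t\omega$. Also $n_i-n_i'\geq(\theta_0-t)/|\delta_i|\to\infty$, so $\varphi\la^{mn_i'}\tau_i\to0$. Lemma~\ref{limit} gives $e^{t\omega}z_*\in\KK_f$, a contradiction.
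\end{proof}

\subsection{Non-Density Results.}

\begin{proof}[Proof of the Main Theorem]
Take $m$ large, and let $\OO\subset\OO_m$ be a small neighborhood of $f_m$. By Theorems~\ref{connected} and~\ref{rigid}, $\MM_d\cap\OO=\Sigma\cap\OO$. By Lemma~\ref{parameters}, this is a nonempty submanifold of codimension two on which $a$ has nonzero differential, and $|a|\to0$ as $m\to\infty$.

Every map in $\Sigma$ has a tangency between $W^u(\sa)$ and $W^s(\sbe)$. The point of tangency lies in $J$, and the common tangent vector tends to $0$ under both forward and backward iteration. So $J$ is not a hyperbolic set. Hence $\OO$ meets $\MM_d$ but contains no hyperbolic map with connected Julia set.
\end{proof}

\begin{corollary}
For $d\geq3$, the connectedness locus $\MM_d$ is not the closure of its interior.
\end{corollary}

Conjugation by the maps $(x,y)\mapsto(Ax+B,Ay+B)$ preserves $a$ and $\MM_d$. Locally it identifies our parameter space with the product of this group and the $d$-dimensional space of maps with $p$ monic and centered. So the Main Theorem holds in that space as well, and there $\Sigma$ has dimension $d-2$. For $d=3$ it is a curve transverse to the slices $a=\mathrm{const}$, which gives the following.

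\begin{corollary}
There are arbitrarily small $a\neq0$ for which the set
\[ \bigl\{(c_0,c_1)\in\C^2:\ \text{the map }(x,y)\mapsto(x^3+c_1x+c_0-ay,\ x)\text{ has connected Julia set}\bigr\} \]
has an isolated point.
\end{corollary}

A family is \emph{weakly stable} if its periodic orbits do not change type. Dujardin and Lyubich proved that a dissipative holomorphic family with persistently connected Julia set is weakly stable \cite{DL}. We apply this to $\Sigma$.

\begin{corollary}
For every $d\geq3$ there is a weakly stable family of dissipative H\'enon maps of degree $d$, with nonconstant Jacobian, which has a persistent quadratic heteroclinic tangency.
\end{corollary}

Along this family the modulus $\log|\rho|/\log|\la|$ is constant, equal to $-m$. This should be compared with the theorem of Dujardin \cite{Du} recalled in the Introduction.

\appendix
\section*{List of Notations}
\addcontentsline{toc}{part}{List of Notations}

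\begin{center}
\begin{tabular}{c|c|p{3.7in}}
\textbf{Notation} & \textbf{Section} & \textbf{Meaning}\\
\hline
$P$, $F$ & 1.1, 3 & The second iterates of $p$ and $f$.\\
$c$ & 1.1 & The critical point which lies in the Julia set.\\
$\alpha,\beta$; $\sa,\sbe$ & 1.1, 3 & Repelling points of $p$; the corresponding saddles of $f$.\\
$\mu,\rho$; $\la$ & 1.1, 3 & The multipliers at $\sa$; the unstable multiplier of $F$ at $\sbe$.\\
$L$, $M$ & 1.1 & The Poincar\'e functions at $\beta$ and $\alpha$.\\
$\KK$, $\BB$ & 1.1, 1.3 & The preimages under $L$ of the filled Julia set and of the basin.\\
$\sigma_{n,j}$, $\omega_l$ & 1.2, 1.3 & The limiting positions of the folds and of their subdivisions.\\
$t_1$, $t_2$ & 2.2 & The excursion of the tangency, and the opposite end.\\
$\chi$, $\nu$ & 2.2 & The phase of $t_2$ and the nonlinearity of $t_1$.\\
$\xi$, $\psi$, $\KK_f$ & 3.1 & The coordinate near $\sbe$, the parametrization of $W^u(\sbe)$, and $\psi^{-1}(K^+)$.\\
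$h_j$, $g$ & 3.2, 3.3 & Local stable and unstable graphs.\\
$\hc$, $\tau$, $\delta$ & 3.3, 3.4 & The tip of the main fold, and the defects of tangency and resonance.\\
$\Sigma$ & 3.4 & The submanifold $\tau=\delta=0$.\\
\end{tabular}
\end{center}

\begin{thebibliography}{HO2}

\bibitem[Be]{Be} E. Bedford, \emph{Dynamics of polynomial diffeomorphisms in $\C^2$: foliations and laminations}, arXiv:1501.01402.

\bibitem[BS1]{BS1} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991), 69--99.

\bibitem[BS6]{BS6} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. VI. Connectivity of $J$}, Ann. of Math. 148 (1998), 695--735.

\bibitem[BSR]{BSR} E. Bedford and J. Smillie, \emph{Real polynomial diffeomorphisms with maximal entropy. II. Small Jacobian}, Ergodic Theory Dynam. Systems 26 (2006), 1259--1283.

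\bibitem[BC]{BC} M. Benedicks and L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991), 73--169.

\bibitem[Bu1]{Bu1} G. Buzzard, \emph{Infinitely many periodic attractors for holomorphic maps of 2 variables}, Ann. of Math. 145 (1997), 389--417.

\bibitem[Bu2]{Bu2} G. Buzzard, \emph{Nondensity of stability for polynomial automorphisms of $\C^2$}, Indiana Univ. Math. J. 48 (1999).

\bibitem[Du]{Du} R. Dujardin, \emph{Degenerate homoclinic bifurcations in complex dimension 2}, arXiv:2306.08160.

\bibitem[DL]{DL} R. Dujardin and M. Lyubich, \emph{Stability and bifurcations for dissipative polynomial automorphisms of $\C^2$}, Invent. Math. 200 (2015), 439--511.

\bibitem[FS]{FS} J. E. Forn{\ae}ss and N. Sibony, \emph{Complex H\'enon mappings in $\C^2$ and Fatou--Bieberbach domains}, Duke Math. J. 65 (1992), 345--380.

\bibitem[FM]{FM} S. Friedland and J. Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.

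\bibitem[HO1]{HO1} J. H. Hubbard and R. Oberste-Vorth, \emph{H\'enon mappings in the complex domain. I}, Publ. Math. IH\'ES 79 (1994), 5--46.

\bibitem[HO2]{HO2} J. H. Hubbard and R. Oberste-Vorth, \emph{H\'enon mappings in the complex domain. II}, in Real and Complex Dynamical Systems, Kluwer, 1995, 89--132.

\bibitem[LR]{LR} M. Lyubich and J. W. Robertson, \emph{The critical locus and rigidity of foliations of complex H\'enon maps}, arXiv:2101.12148.

\bibitem[Mi]{Mi} J. Milnor, \emph{Dynamics in One Complex Variable}, third edition, Princeton University Press, 2006.

\bibitem[Pa]{Pa} J. Palis, \emph{A differentiable invariant of topological conjugacies and moduli of stability}, Ast\'erisque 51 (1978), 335--346.

\bibitem[RT]{RT} R. Radu and R. Tanase, \emph{Semi-parabolic tools for hyperbolic H\'enon maps and continuity of Julia sets in $\C^2$}, arXiv:1508.03625.

\bibitem[Xe]{Xe} J. X\'enelkis de H\'enon, \emph{H\'enon maps: a list of open problems}, Arnold Math. J. (2024), arXiv:2312.03907.

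\end{thebibliography}

\end{document}
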